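\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\cost}{cost}

\title{Quantum simulation of the $\Phi^4_3$ model\\ via low regularity integrators}
\author{Claude}
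\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the real-time dynamics of the renormalised $\phi^4$ quantum field theory in $2+1$ dimensions, on a torus and at any coupling, can be simulated to accuracy $\eps$ with a number of qubits and gates polylogarithmic in $1/\eps$. The estimate holds for all states of bounded energy and includes the error due to the ultraviolet cutoff. Earlier algorithms for this model need a power of $1/\eps$ and treat the continuum limit perturbatively. Our scheme carries the principle of low regularity integrators over to Fock space: the dominant oscillations are integrated exactly, and what remains is a sum of commutators that diverge only logarithmically. It is combined with a nonperturbative bound showing that states of bounded energy contain only polylogarithmically many particles.
\end{abstract}

\tableofcontents

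\section{Introduction}

We study the Schr\"odinger equation of the $\Phi^4_3$ model, which is the quantisation of the cubic Klein--Gordon equation in two space dimensions:
\begin{equation}\label{ev}
i\partial_t\psi=H\psi,\qquad H=H_0+V,\qquad V=\int_{\T^2}\big(g\,\wick{\phi^4}+\mu\,\wick{\phi^2}\big)\,dx .
\end{equation}
Here $\T^2=(\R/2\pi\Z)^2$ has total mass one, colons denote normal ordering, and
\[
\phi(x)=\sum_{k\in\K}\frac{a_k+a_{-k}^*}{\sqrt{2\omega_k}}\,e^{ik\cdot x},\qquad
H_0=\sum_{k\in\K}\omega_ka_k^*a_k,\qquad \omega_k=\sqrt{1+|k|^2}.
\]
These operators act on the bosonic Fock space $\F_J$ of the modes $\K=\{k\in\Z^2:\omega_k\le\Lambda\}$, where $\Lambda=2^J$, $J\ge1$, is the ultraviolet cutoff. The number operator is $N=\sum_k a_k^*a_k$. The physical theory is the limit $J\to\infty$, with $\mu$ depending on $J$ as specified in Section~\ref{sec:idea}.

The simulation of $\phi^4$ theory on a quantum computer was initiated by Jordan, Lee and Preskill \cite{JLP}. They place a register at each site of a lattice of spacing $a\sim\Lambda^{-1}$ and argue by effective field theory that the discretisation error is $O(a^2)$. In two space dimensions, accuracy $\eps$ then takes of order $\eps^{-1}$ registers. Later work has improved the circuits \cite{Hardy} and has given rigorous gate counts for the lattice model \cite{LS,LC}, again with one register per site or mode. Encodings by lists of particles \cite{BMTV,KHKL} need only logarithmically many qubits per particle, but the number of particles has to be prescribed, and the norm of the interaction still grows like a power of $\Lambda$. Two questions, both raised in Preskill's survey \cite{Pre}, have to our knowledge remained open for \eqref{ev}. Can the error with respect to the continuum theory be bounded rigorously? Can the resources be polylogarithmic instead of polynomial?

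We answer the first question positively, and the second positively for the cutoff and the accuracy. For states of energy at most $E$, the continuum evolution over time $t$ is simulated with
\begin{equation}\label{claim}
\mathfrak q^C\ \text{qubits and}\ (1+t)\,\mathfrak q^C\ \text{gates},\qquad
\mathfrak q=2+g+g^{-1}+|\mu_*|+E+\log\frac{1+t}{\eps},
\end{equation}
where $\mu_*$ is the renormalised mass parameter and $C$ is an absolute constant. Neither weak coupling nor a spectral gap is assumed. The difficulties are specific to $2+1$ dimensions: the mass and the vacuum energy diverge even after normal ordering, and the number of particles in the vacuum diverges too, so that the limit does not live in Fock space \cite{Gl,GJ}.

The guiding idea comes from the low regularity integrators of Alama Bronsard, Bruned and Schratz \cite{ABS}, which build on \cite{BS,RS}. There, the dominant oscillations in Duhamel's formula are integrated exactly, only lower order parts are approximated, and the errors are commutators that need less regularity than the operators they are made of. We apply this to \eqref{ev}, where powers of $\Lambda$ play the role of lost derivatives. In contrast with \cite{ABS}, we exponentiate the integrated terms one frequency shell at a time, so that no diagram with more than two vertices has to be implemented. The resulting map is a unitary relative of Glimm's dressing transformation \cite{Gl}; unitary dressings go back at least to \cite{Ne}, and their use scale by scale to \cite{GW}. The bound on the particle number combines the variational method of Barashkov and Gubinelli \cite{BG} with the pull-through formula, as used by Rosen \cite{Ro} in one space dimension. On the algorithmic side we use block encodings \cite{GSLW}, the interaction picture \cite{LW} and the dyadic state preparation of \cite{BBMN}.

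The scheme is given in Definition~\ref{def:scheme}. Our main results are Theorem~\ref{thm:cutoff}, which bounds its cost by a polynomial in $\log\Lambda$, and Theorem~\ref{thm:cont}, which is the precise form of \eqref{claim}.

\subsection{Dominant oscillations and commutators}\label{sec:idea}

We first fix the parameters and the class of data. We abbreviate $\omega_{k_i}$ to $\omega_i$.

\begin{assumption}[parameters]\label{ass:par}
The numbers $g>0$ and $\mu_*\in\R$ are arbitrary, and
\[
\mu=\mu_J=\mu_*+12g^2\sigma_J,\qquad
\sigma_J=\sum_{\substack{k_1+k_2+k_3=0\\ \omega_i\le2^J}}\frac1{\omega_1\omega_2\omega_3(\omega_1+\omega_2+\omega_3)} .
\]
\end{assumption}

This is the usual second order mass counterterm. Since $\K$ is finite, $H$ is a Schr\"odinger operator in finitely many variables with a confining polynomial potential. It has compact resolvent, Schwartz eigenfunctions and a positive ground state. We write $E_0$ for its lowest eigenvalue and $\hat H=H-E_0$, and we add a subscript $J$ when the cutoff varies.

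\begin{assumption}[data]\label{ass:data}
The initial state has \emph{energy at most $E$} for some $E\ge1$, meaning that it lies in the range of the spectral projection $\one(\hat H\le E)$.
\end{assumption}

Throughout, $C$ denotes absolute constants which may change from line to line. We set
\[
\ell=2+g+g^{-1}+|\mu_*|+J
\]
and write $x\lesssim y$, or $x=O(y)$, for $|x|\le\ell^Cy$. Thus powers of $\log\Lambda$ are treated as constants.

To see the mechanism, consider the part $A$ of $V$ that creates four particles with frequencies of order $R$. On the Fock vacuum it has norm of order $gR$. A scheme that samples $V$ at points in time, even in the interaction picture, therefore has a cost proportional to $\Lambda$. However, each term of $A$ oscillates under the free flow with frequency $\Phi=\omega_1+\dots+\omega_4\sim R$. Let $\Gamma$ be obtained from $A$ by dividing each term by $\Phi$, and put $X=A+A^*$ and $S=\Gamma-\Gamma^*$. Then $[H_0,S]=X$, and the Duhamel integral of $X$ can be computed exactly:
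\[
-i\int_0^te^{isH_0}Xe^{-isH_0}\,ds=S-e^{itH_0}Se^{-itH_0}.
\]
The right hand side has size $g$ instead of $gR$. If $Y$ denotes further interaction terms, differentiating $e^{sS}(H_0+sX+Y)e^{-sS}$ in $s$ gives
\begin{equation}\label{step}
e^{S}(H_0+X+Y)e^{-S}=H_0+Y+\int_0^1e^{sS}\,[S,sX+Y]\,e^{-sS}\,ds .
\end{equation}
We shall use this identity only with $S$ truncated to a finite matrix. The products $SX$ and $XS$ are still of size $R$. Their difference, as we will prove, is a number plus an operator whose kernels are $O(1)$, and the same holds for $[S,Y]$ if $Y$ contains no frequencies above $R$. The number only changes the global phase.

\subsection{Main strategy of the quantum scheme}

Let $\Pi_n=\one(N\le n)$. A vector in the range of $\Pi_n$ can be stored in $CnJ$ qubits. Applying \eqref{step} to each dyadic shell, from the highest one downwards, we obtain a unitary $U$, a number $c$ and an operator $W$ with $\|W\|\lesssim n^5$ such that
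\begin{equation}\label{strategy}
\Pi_ne^{-itH}\psi=U^*e^{-it(H_0+c+W)}U\,\Pi_n\psi+O\big(t\Lambda n^4e^{-\theta\sqrt n}\big).
\end{equation}
Both $U$ and $W$ are realised by small circuits, and $e^{-itH_0}$ is a diagonal phase. The estimate \eqref{strategy} holds as long as $e^{\theta\sqrt N}e^{-isH}\psi$ stays bounded for $0\le s\le t$. We prove this under Assumption~\ref{ass:data} with $\theta=(\ell E)^{-C}$, so $n$ can be polylogarithmic. Finally, one more use of \eqref{step} compares the cutoffs $\Lambda$ and $\Lambda/2$ and shows that the cutoff error is a negative power of $\Lambda$. Any such power suffices, because the cost depends only on $\log\Lambda$.

\begin{remark}
Our results concern the evolution of a given state. We do not treat the preparation of that state, for which \cite{JLP} use an adiabatic path with a gap. The exponent in \eqref{claim} is not optimised. The size of the torus is our unit of length, so a large volume appears through large values of $g$, $|\mu_*|$ and $E$. The dependence on these is polynomial, not polylogarithmic.
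\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec:vert} defines the dominant part of $V$ and estimates its commutators. Section~\ref{sec:dress} constructs $U$ and $W$ and bounds the local error (Proposition~\ref{prop:local}). Section~\ref{sec:number} proves the bound on the particle number (Theorem~\ref{thm:number}). The scheme is assembled in Section~\ref{sec:scheme} and applied to the continuum theory in Section~\ref{sec:cont}.

\section{Decorated vertices}\label{sec:vert}

This section describes the operators of the scheme through their kernels. Each bound on the norm of a kernel comes with a circuit that realises it. The outcome is the commutator estimate of Corollary~\ref{cor:comm}.

We use the following sums, in which $R\ge1$, $P\in\Z^2$ and $k_i\in\K$:
\begin{equation}\label{sums}
\begin{gathered}
\sum_{\omega_k\le R}\frac1{\omega_k}\le CR,\qquad \sum_{\omega_k\le C\Lambda}\frac1{\omega_k^{2}}\lesssim1,\qquad
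\sum_{k_1\pm k_2=P}\frac1{\omega_1\omega_2}\lesssim1,\\
\sum_{k_1+k_2+k_3=P}\frac1{\omega_1\omega_2\omega_3(\omega_1+\omega_2+\omega_3)}\lesssim1 .
\end{gathered}
\end{equation}
The third follows from the second by Cauchy--Schwarz, and the fourth from the second and third. In particular $|\mu|\lesssim1$.

\subsection{Definitions and dominant parts}

Circuits consist of arbitrary one- and two-qubit gates. Let $n$ be the bound on the particle number. We call a function \emph{computable} if it can be evaluated to accuracy $\delta$ in time polynomial in $\ell$, $n$ and $\log(1/\delta)$.

\begin{definition}
Let $M$ be a matrix whose rows and columns are indexed by bit strings. We write $\cost(M)\le\alpha$ if, for every $\delta\in(0,1)$, there is a circuit of size polynomial in $\ell$, $n$ and $\log(1/\delta)$ whose block with all auxiliary qubits equal to zero is within $\delta$ of $M/\alpha$. In particular $\|M\|\le\alpha$.
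\end{definition}

We need two standard facts.
\begin{itemize}
\item[(Q1)] Cost is submultiplicative and subadditive, for polynomially many factors or terms. It is unchanged by taking adjoints or tensoring with an identity. Multiplication by a computable function of modulus at most one has cost one, and so has appending or erasing a bit string computable from the other registers \cite{GSLW}.
\item[(Q2)] Let $M$ be Hermitian with $\cost(M)\le\alpha$, and let $M_0$ be diagonal with computable real entries bounded by $\alpha_0$. Then $e^{-it(M_0+M)}$ can be applied with error $\delta$ using $L$ qubits and $(1+\alpha|t|)L$ gates, where $L$ is polynomial in $\ell$, $n$ and $\log\big((2+\alpha_0+\alpha+|t|)/\delta\big)$ \cite{LW}.
\end{itemize}
These rules will be nested only a bounded number of times, so all polynomials have bounded degree.

A kernel $z$ on $\K^{p+q}$, with $p$ creation legs and $q$ annihilation legs, defines the monomial
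\[
\Op(z)=\sum z(k_1,\dots,k_{p+q})\,a^*_{k_1}\cdots a^*_{k_p}a_{k_{p+1}}\cdots a_{k_{p+q}} .
\]
Unless stated otherwise, $z$ is viewed as a matrix with the annihilation legs as inputs and the creation legs as outputs. Its operator norm $\|z\|$ is at most its $\ell^2$ norm $\|z\|_2$. We write $\ul M=\Pi_nM\Pi_n$ for the truncation of an operator $M$.

We store an $m$-particle wave function, $m\le n$, as the corresponding symmetric superposition of the strings $|m\rangle|k_1,\dots,k_m,0,\dots,0\rangle$. Truncated operators are extended by zero outside this code space. On $m$-particle vectors,
\[
\Op(z)=\frac{\sqrt{m!\,(m-q+p)!}}{(m-q)!}\ \mathrm{Sym}_{m-q+p}\,(z\otimes1)\,\mathrm{Sym}_m .
\]
The symmetriser $\mathrm{Sym}_m$ is the product over $r\le m$ of the averages of transpositions $r^{-1}\sum_{i\le r}(i\ r)$, so it has cost one. Hence, for a bounded number of legs,
\begin{equation}\label{Nest}
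\|\Op(z)\psi\|\le C\|z\|\,\|(N+1)^{(p+q)/2}\psi\|,\qquad \cost\big(\ul{\Op(z)}\big)\le n^{(p+q)/2}\cost(z).
\end{equation}

\begin{definition}
A \emph{vertex of size $R\le\Lambda$} with $p$ creation legs is a kernel
\[
w(k)=d(k)\,\frac{\one(k_1+\dots+k_p=k_{p+1}+\dots+k_4)}{\sqrt{\omega_1\omega_2\omega_3\omega_4}},
\]
whose decoration $d:\K^4\to[-1,1]$ is computable and vanishes unless all $\omega_i\le R$. We write $w^{q|4-q}$ for the matrix obtained by declaring any $q$ of its legs to be inputs and the others to be outputs.
\end{definition}

\begin{lemma}\label{lem:vertex}
A vertex of size $R$ satisfies the following bounds, for any numbering of its legs.
\begin{itemize}
\item[(i)] $\cost(w^{q|4-q})\lesssim\alpha_q$, where $(\alpha_0,\dots,\alpha_4)=(R,R^{1/2},1,R^{1/2},R)$.
\item[(ii)] $\cost\big((\omega_1^{-1/2}w)^{0|4}\big)\lesssim R^{1/2}$. If leg $1$ is the input, then $\cost\big((\omega_1^{1/2}w)^{1|3}\big)\lesssim R^{1/2}$.
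\item[(iii)] If $w$ vanishes for $\omega_2>\nu$, then $\|w\|_2\lesssim(\nu R)^{1/2}$ and $\|\omega_1^{-1/2}w\|_2\lesssim\nu^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v_\gamma=\sum_{\omega_k\le R}\omega_k^{-\gamma}|k\rangle$. Its part with $2^{i-1}<\omega_k\le2^i$ is a normalised uniform superposition over a box of $C4^i$ points, multiplied by a computable function bounded by $C2^{i(1-\gamma)}$. Summing over $i$ gives $\cost(v_1)\lesssim1$ and $\cost(v_{1/2})\lesssim R^{1/2}$. For fixed signs, consider the maps
\[
T_r|P\rangle=|P\rangle\otimes\sum_{\substack{\pm k_1\pm\dots\pm k_r=P\\ \omega_i\le R}}(\omega_1\cdots\omega_r)^{-1/2}|k_1,\dots,k_r\rangle .
\]
The maps $T_0$ and $T_1$ have cost one. For the part of $T_2$ with $\omega_1\le\omega_2$, prepare $v_1$ on the first leg, compute $k_2$, and multiply by $(\omega_1/\omega_2)^{1/2}\one(\omega_1\le\omega_2\le R)$. The other part is treated with the legs exchanged, so $\cost(T_2)\lesssim1$. For $T_3$ and $T_4$, prepare $v_{1/2}$ on one or two legs and apply $T_2$ to the remaining momentum. This gives $\cost(T_3)\lesssim R^{1/2}$ and $\cost(T_4)\lesssim R$.

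The matrix $w^{q|4-q}$ is now the following composition. Append the signed sum $P$ of the inputs. Create the outputs with $T_{4-q}$. Multiply by $d$. Remove the inputs with $T_q^*$. Erase $P$, which is a function of the outputs. This proves (i). For (ii), use $v_1$ in place of one copy of $v_{1/2}$ in $T_4$, respectively omit the weight in $T_1$. Part (iii) follows from \eqref{sums} by summing first over $k_3$ and $k_4$.
\end{proof}

We have $g\int\wick{\phi^4}=\frac g4\sum_{p=0}^4\binom4p\Op(w_p)$, where $w_p$ is the vertex with $p$ creation legs and $d=1$. To each term we attach its largest frequency $\rho=\max_i\omega_i$ and its phase $\Phi=\sum_{i\le p}\omega_i-\sum_{i>p}\omega_i$. The term belongs to \emph{shell $j$} if $2^{j-1}<\rho\le2^j$.

\begin{definition}\label{def:dom}
For $0\le j\le J$, let $A_j$ be the sum of those terms of $g\int\wick{\phi^4}$ in shell $j$ for which either $p=4$, or $p=3$ and $\omega_4\le\rho/2$. The \emph{dominant part} of shell $j$ is $X_j=A_j+A_j^*$. The \emph{lower part} $B_j$ consists of the other terms in shell $j$. Let $\Gamma_j$ be obtained from $A_j$ by dividing each term by its phase, and let $S_j=\Gamma_j-\Gamma_j^*$.
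\end{definition}

With $Q=\mu\int\wick{\phi^2}$, this gives
\[
V=\sum_{j=0}^J(X_j+B_j)+Q,\qquad [H_0,S_j]=X_j .
\]
The conditions in Definition~\ref{def:dom} are inequalities between the integers $\omega_i^2$ and powers of $4$, so they can be tested exactly. In $A_j$ one has $\Phi\ge\rho/2>2^{j-2}$. The kernels of $S_j$ are therefore vertices of size $2^j$ multiplied by $O(2^{-j})$.

\begin{lemma}\label{lem:low}
The kernels of $B_j$ and of $Q$ have cost $O(1)$.
\end{lemma}

\begin{proof}
For $p=2$ use Lemma~\ref{lem:vertex}(i). For $p=3$ the input leg satisfies $\omega_4>2^{j-2}$, so its weight $\omega_4^{-1/2}$ compensates the bound $2^{j/2}$ of Lemma~\ref{lem:vertex}(ii). The case $p=1$ is the adjoint. The kernels of
\[
\int\wick{\phi^2}=\sum_k(2\omega_k)^{-1}(2a_k^*a_k+a_k^*a_{-k}^*+a_ka_{-k})
\]
are diagonal or are built from $v_1$. The number $\sigma_J$ in $\mu$ need not be computed classically. Indeed, with $\sigma_{-1}=0$, we have $\sigma_j-\sigma_{j-1}=\langle0|T_3^*fT_3|0\rangle$ for $R=2^j$ and a computable function $|f|\le2^{1-j}$. So $\sigma_J$ has cost $O(1)$ as a $1\times1$ matrix.
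\end{proof}

\subsection{Contracted vertices}

By Wick's theorem, the commutator of two monomials is a sum of monomials obtained by contracting $r\ge1$ annihilation legs of one factor with creation legs of the other. The terms with $r=0$, which would be too large, cancel.

\begin{lemma}\label{lem:contr}
Let $z$ be a contraction of $r\in\{1,2,3\}$ legs between two vertices $w,w'$ of size $R$. Then $\cost(z)\lesssim R$ for every division of its free legs into inputs and outputs. In particular $\|z\|_2\lesssim R$. If $r\le2$ and one free leg is restricted to frequencies at most $\nu$, then $\|z\|_2\lesssim(\nu R)^{1/2}$.
\end{lemma}

\begin{proof}
Suppose that $w$ has $q$ free inputs and $w'$ has $q'$ free outputs. View the contracted legs as outputs of $w$ and inputs of $w'$. Then $z$ is the product of $w'\otimes1$ and $w\otimes1$, and its cost is $O(\alpha_q\alpha_{q'})$. Reversing the direction of the contracted legs gives the bound $O(\alpha_{4-r-q}\alpha_{4-r-q'})$. A product $\alpha_a\alpha_b$ with $1\le a,b\le3$ is at most $R$. So we are done unless $\{q,q'\}=\{0,4-r\}$. After taking an adjoint, this means that all free legs are outputs.

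In that case, if $r=2$ the cost is $O(\alpha_0\alpha_2)=O(R)$. If $r$ is odd, the matrix of $w'$ has a single leg on one side. For $r=1$ it is the contracted leg. For $r=3$ it is the free leg, whose momentum equals that of the free leg of $w$ up to sign. In both cases the weight $\omega^{-1/2}$ of this leg can be moved to $w$, and Lemma~\ref{lem:vertex}(ii) gives the cost $O(R^{1/2}R^{1/2})$.

For the last claim, let $w$ be the vertex with the restricted leg. Repeat the previous paragraph, using Lemma~\ref{lem:vertex}(iii) for $w$.
\end{proof}

\begin{corollary}\label{cor:comm}
\begin{itemize}
\item[(i)] If $w$ is a vertex of size $2^j$, then $[S_j,\Op(w)]$ is a number $O(2^j)$ plus boundedly many monomials with $2$, $4$ or $6$ legs, whose kernels have cost $O(1)$ and $\ell^2$ norm $O(1)$. For $4$ or $6$ legs, restricting one leg to frequencies at most $\nu$ reduces the $\ell^2$ norm to $O((2^{-j}\nu)^{1/2})$.
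\item[(ii)] A contraction of $r$ legs between $S_j$ and an arbitrary kernel $z$ has $\ell^2$ norm $O(2^{-j/2}\|z\|_2)$ if $1\le r\le3$, and $O(\|z\|_2)$ if $r=4$.
\end{itemize}
\end{corollary}

\begin{proof}
Recall the factor $2^{-j}$ in the kernels of $S_j$. Part (i) is Lemma~\ref{lem:contr}, and the number comes from $r=4$. In (ii) the contraction applies a matrix of norm $O(2^{-j}\alpha_r)$, with $R=2^j$, to $r$ legs of the vector $z$.
\end{proof}

\section{Integration of the dominant oscillations}\label{sec:dress}

We now remove the dominant parts with \eqref{step}. Truncating the particle number spoils the commutator estimates near $N=n$, so we first show that the maps $e^{\ul S_j}$ create few particles. We measure this in the norms
\[
\|\psi\|_\theta=\|e^{\theta\sqrt N}\psi\|,\qquad 0<\theta\le1 .
\]

\subsection{Dressing maps}

\begin{definition}\label{def:UW}
Let $n\ge16$ and let $j_0$ be the least integer with $2^{j_0}\ge n^3$. For $j_0\le j\le J$ and $s\in[0,1]$ set
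\[
U_{j,s}=e^{\ul S_{j_0}}\cdots e^{\ul S_{j-1}}e^{s\ul S_j},\qquad U=U_{J,1},\qquad B=V-\sum_{j\ge j_0}X_j ,
\]
with $U=1$ if $j_0>J$. For $i\le j$ write $[S_j,X_i]=c_{ji}+R_{ji}$, where $c_{ji}\in\R$ is the fully contracted term. Define
\[
W=U\ul BU^*+\sum_{j\ge j_0}\int_0^1U_{j,s}\Big(s\ul R_{jj}+\sum_{j_0\le i<j}\ul R_{ji}\Big)U_{j,s}^*\,ds,\qquad
c=\sum_{j\ge j_0}\Big(\frac{c_{jj}}2+\sum_{j_0\le i<j}c_{ji}\Big).
\]
\end{definition}

The maps $U_{j,s}$ are unitary and commute with $\Pi_n$. The operator $W$ is Hermitian, and $|c|\lesssim\Lambda$.

\begin{lemma}\label{lem:weight}
There is $\theta_0=\ell^{-C}$ with the following property. If $\theta\le\theta_0$, every product $\mathcal U$ of at most $4J$ factors $e^{s\ul S_j}$, with $|s|\le1$ and $j\ge j_0$, satisfies $\|\mathcal U\psi\|_\theta\le2\|\psi\|_\theta$.
\end{lemma}

\begin{proof}
Let $\one_m=\one(N=m)$ with $m\le n$. Write $\Gamma_j=\Gamma+\Gamma'$, where $\Gamma$ has four creation legs and $\Gamma'$ has three. By \eqref{Nest}, Lemma~\ref{lem:vertex} and $2^j\ge n^3$,
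\[
\|\Gamma'\one_m\|\lesssim2^{-j/2}(m+1)^2\lesssim\sqrt{m+1}.
\]
The term of $[\Gamma^*,\Gamma]$ with $r$ contractions has a kernel of operator norm $O(2^{-2j}\alpha_r^2)$, with $R=2^j$. Hence $\|[\Gamma^*,\Gamma]\one_m\|\lesssim1+2^{-j}(m+1)^3\lesssim1$, and
\[
\|\Gamma\one_m\|^2\le\|\Gamma^*\one_m\|^2+\ell^C=\|\Gamma\one_{m-4}\|^2+\ell^C .
\]
By induction $\|\Gamma\one_m\|\lesssim\sqrt{m+1}$ as well.

Conjugation by $e^{\theta\sqrt N}$ multiplies $\Gamma\one_m$, $\Gamma'\one_m$ and their adjoints by numbers within $C\theta/\sqrt{m+1}$ of one. Therefore $e^{\theta\sqrt N}\ul S_je^{-\theta\sqrt N}$ differs from the skew-adjoint operator $\ul S_j$ by at most $\theta\ell^C$ in norm. Gronwall's lemma gives $\|e^{s\ul S_j}\psi\|_\theta\le e^{\theta\ell^C}\|\psi\|_\theta$, and the claim follows.
\end{proof}

\subsection{Local error analysis}

\begin{proposition}\label{prop:local}
One has $\cost(U)\le1$ and $\cost(W)\lesssim n^5$. For $\theta\le\theta_0$,
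\begin{equation}\label{local}
\big\|U\Pi_nH\psi-(H_0+c+W)U\Pi_n\psi\big\|\lesssim\Lambda n^4e^{-\theta\sqrt n}\|\psi\|_\theta .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Nest}, Lemmas~\ref{lem:vertex} and~\ref{lem:low}, and Corollary~\ref{cor:comm},
\[
\cost(\ul S_j)\lesssim n^2,\qquad\cost(\ul B)\lesssim2^{j_0}n^2\lesssim n^5,\qquad\cost(\ul R_{ji})\lesssim n^3 .
\]
By (Q2), each $e^{s\ul S_j}$ has cost one, and hence so has $U_{j,s}$. The integrands in $W$ have Lipschitz constant $O(n^5)$. To accuracy $\delta$, the integrals may thus be replaced by averages over $2^b$ dyadic nodes with $b\le C\log(\ell n/\delta)$. Such an average is realised by preparing and unpreparing a uniform superposition of the $b$ digits of $s$, each digit controlling one factor $e^{2^{-i}\ul S_j}$. This proves the bounds on the cost.

Since $H_0$ commutes with $\Pi_n$, we have $[H_0,\ul S_j]=\ul X_j$. Applying \eqref{step} for $j=J,J-1,\dots,j_0$ gives, on the range of $\Pi_n$,
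\[
U\ul HU^*=H_0+U\ul BU^*+\sum_{j\ge j_0}\int_0^1U_{j,s}\Big[\ul S_j,\ s\ul X_j+\sum_{j_0\le i<j}\ul X_i\Big]U_{j,s}^*\,ds .
\]
The difference $[\ul S_j,\ul X_i]-\Pi_n[S_j,X_i]\Pi_n$ vanishes on vectors with at most $n-4$ particles, and it has norm $O(\Lambda n^4)$. When the identity is applied to $U\Pi_n\psi$, this difference acts on $U_{j,s}^*U\Pi_n\psi$. By Lemma~\ref{lem:weight}, the part of this vector with $N>n-4$ has norm at most $Ce^{-\theta\sqrt n}\|\psi\|_\theta$. Finally, $\Pi_nH\psi-\ul H\psi=\Pi_nV(1-\Pi_n)\psi$ has norm $O(\Lambda n^2e^{-\theta\sqrt n}\|\psi\|_\theta)$.
\end{proof}

\section{Particle number at bounded energy}\label{sec:number}

It remains to bound $\|\psi\|_\theta$ under Assumption~\ref{ass:data}. This is the nonperturbative part of the argument, and the only one that uses the sign of $g$. We first control the Fourier coefficients of Wick powers by $\hat H$. These estimates are then inserted into the nested commutators of $V$ with annihilation operators.

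\subsection{Form bounds for Wick powers}

\begin{proposition}\label{prop:form}
Let $P\in\Z^2$, $\Omega\ge\omega_P$ and $h(x)=\cos(P\cdot x+\vartheta)$ with $\vartheta\in\R$. Put $(\kappa_1,\kappa_2,\kappa_3)=(\omega_P\Omega^{1/2},\omega_P,\omega_P^{1/2})$. Then
\[
\pm\kappa_r\int h\,\wick{\phi^r}\le\hat H+\ell^C\Omega,\qquad r=1,2,3 .
\]
\end{proposition}

\begin{proof}
We may assume $|P|\le3\Lambda$, since otherwise the left hand side vanishes. Let $V'=V+\kappa_r\int h\wick{\phi^r}$ and $\lambda=\Omega^{1/2}$. As $\vartheta$ is arbitrary, it suffices to show that the lowest eigenvalue $E_0'$ of $H_0+V'$ is at least $E_0-\ell^C\lambda^2$. We follow \cite{BG}. Because logarithmic losses are allowed, no paraproducts are needed.

\emph{Step 1: variational formula.} Let $(\mathsf B_\tau)_{\tau\in[0,1]}$ be a cylindrical Brownian motion on $L^2(\R\times\T^2)$. Let $\mathcal J$ be the operator $(1-\partial_t^2-\Delta)^{-1/2}$ composed with the projection onto the spatial modes $\K$. Put $\xi_\tau=\mathcal J\mathsf B_\tau$ and $\xi=\xi_1$. The spatial Fourier coefficients of $\xi$ have covariance
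\[
G_k(t)=\one_{k\in\K}\,\frac{e^{-\omega_k|t|}}{2\omega_k}.
\]
Let $F(\xi)=\int_0^TV'(\xi(t))\,dt$. By the Feynman--Kac formula and the positivity of the ground state, $E_0'=-\lim_{T\to\infty}T^{-1}\log\E e^{-F(\xi)}$. The functional $F$ is bounded below and square integrable. For such functionals the Bou\'e--Dupuis formula \cite{BD,Us}, in the form used in \cite{BG}, states that
\begin{equation}\label{BDf}
-\log\E e^{-F(\xi)}=\inf_u\E\Big[F(\xi+\Theta)+\frac12\int_0^1\|u_\tau\|^2d\tau\Big],\qquad\Theta=\mathcal J\int_0^1u_\tau\,d\tau .
\end{equation}
The infimum is over progressively measurable $u$ with $\E\int_0^1\|u_\tau\|^2d\tau<\infty$.

Write $\xi^{:r:}$ for Wick powers. At each fixed $t$,
\[
V'(\xi+\Theta)=V'(\xi)+\int_{\T^2}\Big(4g\xi^{:3:}\Theta+f_1\Theta+(6g\xi^{:2:}+f_2)\Theta^2+f_3\Theta^3+g\Theta^4\Big),
\]
where $(f_1,f_2,f_3)=(2\mu\xi+e_1,\ \mu+e_2,\ 4g\xi+e_3)$. Here $e_i=\binom ri\kappa_rh\,\xi^{:r-i:}$ for $i\le r$, and $e_i=0$ otherwise. Define
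\[
Y_\tau=4g\,\mathcal J(\one_{[0,T]}\xi_\tau^{:3:}),\qquad Z=\mathcal J\int_0^1Y_\tau\,d\tau,\qquad\zeta=\Theta+Z,\qquad c_T=\frac12\E\int_0^1\|Y_\tau\|^2d\tau .
\]
Since $Y$ is a martingale and $u$ is adapted,
\begin{equation}\label{square}
\begin{aligned}
\E\Big[\int_0^T\!\!\int4g\xi^{:3:}\Theta+\frac12\int_0^1\|u_\tau\|^2d\tau\Big]
&=-c_T+\frac12\E\int_0^1\|u_\tau+Y_\tau\|^2d\tau\\
&\ge-c_T+\frac12\E\int_0^T\|\zeta\|_{H^1}^2dt .
\end{aligned}
\end{equation}

\emph{Step 2: stochastic estimates.} Let $|f|_s=\sum_i2^{-si}\|\Delta_if\|_\infty$, where the $\Delta_i$ are Littlewood--Paley blocks on $\T^2$. At a fixed $t\in[0,T]$ set
\[
K=1+|\xi^{:2:}|_1+\lambda^{-1}|f_1|_1+|f_2|_1+\lambda^{-1}|f_2|_{1/2}+|f_3|_{1/2}+\|Z\|_{H^{1/2}}+\|\xi^{:2:}Z\|_{H^{-1}} .
\]
We claim that, uniformly in $t$ and $T$,
\begin{equation}\label{stoch}
\E K^{16}\lesssim1,\qquad\Big|\E\int\xi^{:2:}Z^2\Big|\lesssim1 .
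\end{equation}
All these fields are trigonometric polynomials of degree at most $C\Lambda$, with coefficients in Wiener chaoses of order at most five. Only $CJ$ blocks are nonzero, and $\|f\|_\infty\le C\|f\|_{L^{16J}}$ by Bernstein's inequality. By hypercontractivity it therefore suffices to estimate second moments, pointwise in $x$.

The Fourier coefficients of $\xi$ have variance at most $\omega_k^{-1}$, and those of $\xi^{:2:}$ have variance $O(1)$ by \eqref{sums}. By translation invariance,
\[
\E|\Delta_i(h\xi^{:2:})(x)|^2\lesssim4^i,\qquad
\E|\Delta_i(h\xi)(x)|^2\le C\sum_{|k|\le C2^i}\frac1{\omega_{k+P}}\le C\min\Big(2^i,\frac{4^i}{\omega_P}\Big).
\]
The same holds with $h=1$ and $P=0$. Together with $|h|_s\le C\omega_P^{-s}$ and $\lambda\ge\omega_P^{1/2}$, this bounds all terms of $K$ that do not contain $Z$.

For the remaining terms, introduce the functions of time
\[
b_p=\sum_{k_1+k_2=p}G_{k_1}G_{k_2},\qquad s_p=\sum_{k_1+k_2+k_3=p}G_{k_1}G_{k_2}G_{k_3}.
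\]
By \eqref{sums} and $\omega_1+\omega_2\ge\omega_{k_1+k_2}$, we have $\|b_p\|_\infty\lesssim1$, $\|b_p\|_{L^1}\lesssim\omega_p^{-1}$ and $\|s_p\|_{L^1}\lesssim1$. Now
\[
\hat Z(t,k)=4g\int_0^1\!\!\int_0^TG_k(t-t')\,\widehat{\xi_\tau^{:3:}}(t',k)\,dt'\,d\tau ,
\]
and the covariance of the $k$-th coefficients of $\xi_\tau$ and $\xi_{\tau'}$ lies between $0$ and $G_k$. Hence $\E|\hat Z(t,k)|^2\lesssim\|G_k\|_{L^2}^2\|s_k\|_{L^1}\lesssim\omega_k^{-3}$, which gives $\E\|Z\|_{H^{1/2}}^2\lesssim1$.

Expand the $k$-th coefficient of $\xi^{:2:}Z$ by Wick's formula. Bound the variance of each multiple integral by the squared norm of its unsymmetrised kernel. For zero, one and two contractions this gives, up to factors $\ell^C$,
\[
\sum_{p\in\K}\omega_p^{-3}\|b_{k-p}\|_\infty,\qquad\sum_pG_{k-p}(0)\,\|b_p\|_{L^1}^2\|b_p\|_\infty,\qquad G_k(0)\,\|s_k\|_{L^1}^2 .
\]
Each is $O(1)$, so $\E\|\xi^{:2:}Z\|_{H^{-1}}^2\lesssim1$. In $\E\int\xi^{:2:}Z^2$, the two legs of $\xi^{:2:}$ must be paired with different copies of $Z$. Its modulus is therefore at most
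\[
Cg^2\sum_p\iint b_p(t-t')\,b_p(t-t'')\,b_p(t'-t'')\,dt'dt''\lesssim\sum_p\|b_p\|_{L^1}^2\|b_p\|_\infty\lesssim1 .
\]
This proves \eqref{stoch}.

\emph{Step 3: deterministic estimates.} Substituting $\Theta=\zeta-Z$, we write
\[
V'(\xi+\Theta)=\int4g\xi^{:3:}\Theta+g\|\Theta\|_{L^4}^4+\Big(V'(\xi)-\int f_1Z+6g\int\xi^{:2:}Z^2\Big)+\mathcal E,
\]
\[
\mathcal E=\int\Big(f_3\Theta^3+(6g\xi^{:2:}+f_2)\zeta^2+(f_1-12g\xi^{:2:}Z)\zeta+f_2Z(Z-2\zeta)\Big).
\]
The bracket has mean $O(1)$. Indeed, $V'(\xi)$ is centred, $f_1$ and $Z$ lie in orthogonal chaoses, and \eqref{stoch} applies to the last term. For $\mathcal E$ we use
\begin{gather*}
\Big|\int fv^3\Big|\le C|f|_{1/2}\|v\|_{L^4}^2\|v\|_{H^{1/2}},\qquad
\Big|\int fvv'\Big|\le C|f|_{1/2}\|v\|_{H^{1/2}}\|v'\|_{H^{1/2}},\\
\Big|\int fv^2\Big|\le C|f|_1\|v\|_{L^2}\|v\|_{H^1},\qquad\Big|\int fv\Big|\le C|f|_1\|v\|_{H^1}.
\end{gather*}
These follow from Besov duality, by estimating the $L^1$ modulus of continuity of the products with H\"older's inequality. Let $\mathcal A=1+\|\zeta\|_{H^1}^2+\|\Theta\|_{L^4}^4$. Then $\|\zeta\|_{L^2}\le2K\mathcal A^{1/4}$, and by interpolation $\|\zeta\|_{H^{1/2}}+\|\Theta\|_{H^{1/2}}\le CK\mathcal A^{3/8}$. With Young's inequality we obtain
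\begin{equation}\label{young}
|\mathcal E|\le\ell^C\big(K^2\mathcal A^{7/8}+\lambda K^3\mathcal A^{1/2}\big)\le\min(g,\tfrac12)\,\mathcal A+\ell^{C}\lambda^2K^{16}.
\end{equation}

\emph{Step 4: conclusion.} Inserting \eqref{square}, \eqref{stoch} and \eqref{young} into \eqref{BDf} gives
\[
-\log\E e^{-F(\xi)}\ge-c_T-T\ell^C\lambda^2 .
\]
Now take $V$ in place of $V'$, so that $e_i=0$ and we may put $\lambda=1$, and choose $u=-Y$ in \eqref{BDf}. Then $\zeta=0$, and $\mathcal A\le CK^4$ because $H^{1/2}\subset L^4$. The same estimates give
\[
-\log\E e^{-\int_0^TV(\xi(t))dt}\le-c_T+T\ell^C
\]
with the same $c_T$. Subtract, divide by $T$ and let $T\to\infty$.
\end{proof}

\subsection{Nested commutators with annihilation operators}

\begin{theorem}\label{thm:number}
There is an absolute constant $C_1\ge1$ such that $\theta_E:=(\ell E)^{-C_1}\le\theta_0$ and every $\psi$ of energy at most $E$ satisfies $\|\psi\|_{\theta_E}\le2\|\psi\|$.
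\end{theorem}

\begin{proof}
For $\mathbf k\in\K^s$ let $P=\sum k_i$ and $\Omega_{\mathbf k}=\sum\omega_i$, so that $\Omega_{\mathbf k}\ge\omega_P$. With $v(y)=gy^4+\mu y^2$, we have
\[
V_{\mathbf k}:=[a_{k_1},[\dots,[a_{k_s},V]]]=\prod_i(2\omega_i)^{-1/2}\int e^{-iP\cdot x}\,\wick{v^{(s)}(\phi)}\,dx ,
\]
which vanishes for $s>4$. Put $|u|_\Omega^2=\|u\|^2+\Omega^{-1}\langle u,\hat Hu\rangle$; this decreases with $\Omega$. Apply Proposition~\ref{prop:form} to the real and imaginary parts of $e^{-iP\cdot x}$ and polarise. For $\Omega\ge\Omega_{\mathbf k}$ this gives
\begin{equation}\label{beta}
|\langle u,V_{\mathbf k}u'\rangle|\le\beta_s(\mathbf k)\,\Omega\,|u|_\Omega|u'|_\Omega,\qquad
\beta_s(\mathbf k)=\frac{\ell^C}{\sqrt{\omega_1\cdots\omega_s}}\times
\begin{cases}\omega_P^{-1/2},&s=1,\\ \omega_P^{-1},&s=2,\\ \omega_P^{-1}\Omega_{\mathbf k}^{-1/2},&s=3,\\ \one_{P=0}\,\Omega_{\mathbf k}^{-1},&s=4.\end{cases}
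\end{equation}
By \eqref{sums}, $\|\beta_s\|_2\lesssim1$ in all four cases. For $s=2,3$ one sums first at fixed $P$, and for $s=4$ one uses $\Omega_{\mathbf k}^2\ge\omega_1\omega_2$.

Suppose first that $\hat H\psi=E'\psi$ with $E'\le E$ and $\|\psi\|=1$. For $\mathbf k\in\K^p$ let $u_{\mathbf k}=a_{k_1}\cdots a_{k_p}\psi$. Commuting the annihilation operators through $H$ gives the pull-through formula
\[
(\hat H+\Omega_{\mathbf k})u_{\mathbf k}=E'u_{\mathbf k}-\sum_{\emptyset\ne I\subset\{1,\dots,p\}}V_{\mathbf k_I}\,u_{\mathbf k_{I^c}} .
\]
Set $y(\mathbf k)=|u_{\mathbf k}|_{\Omega_{\mathbf k}}$, with $\Omega_\emptyset=1$. Pairing with $u_{\mathbf k}$ and using \eqref{beta}, we find
\[
y(\mathbf k)\le\frac E{\Omega_{\mathbf k}}\|u_{\mathbf k}\|+\sum_{1\le|I|\le4}\beta_{|I|}(\mathbf k_I)\,y(\mathbf k_{I^c}).
\]
Let $x_p$ be the norm of $y$ in $\ell^2(\K^p)$, so that $x_0\le\sqrt{1+E}$. If $p\ge2E$, the first term on the right is at most $y(\mathbf k)/2$, because $\Omega_{\mathbf k}\ge p$.

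For $p<2E$ a crude bound suffices. The Wick constant is at most $C\Lambda$, so $V\ge-\ell^C\Lambda^2$. Also $E_0\le0$, by testing with the Fock vacuum. Hence $\sum_k\|a_ku\|^2\le\langle u,H_0u\rangle\le\langle u,(\hat H+\ell^C\Lambda^2)u\rangle$, and the first term has $\ell^2$ norm $O(E\Lambda x_{p-1})$. Thus, for some $b=\ell^C$,
\[
x_p\le b\sum_{s=1}^{\min(4,p)}p^sx_{p-s}+\one_{p<2E}\,bE\Lambda\,x_{p-1}.
\]
By induction $x_p\le x_0(E\Lambda)^{\min(p,2E)}(5bp)^p\le M(5bp)^p$, where $M=\sqrt{1+E}\,(E\Lambda)^{2E}$.

On the other hand, $x_p^2\ge\langle\psi,N(N-1)\cdots(N-p+1)\psi\rangle$. For $m\ge2p$ this is at least $(m/2)^p\|\one(N\ge m)\psi\|^2$. Choosing $p=\lfloor\sqrt m/(20b)\rfloor$ yields
\begin{equation}\label{tail}
\|\one(N\ge m)\psi\|\le eM\exp\big(-\sqrt m/(20b)\big).
\end{equation}

We now pass to superpositions. Let $D$ be the rank of $\one(\hat H\le E)$. The right hand side of \eqref{tail} is at most $1/2$ for some $m=m_1\le(\ell E)^C$. Summing over an orthonormal eigenbasis gives $\frac34D\le\operatorname{Tr}\Pi_{m_1}\le(1+|\K|)^{m_1}$. By Cauchy--Schwarz, every unit vector of energy at most $E$ satisfies \eqref{tail} with $M$ replaced by $M\sqrt D\le\exp((\ell E)^C)$. Consequently $\|\psi\|_{1/(40b)}\le\exp((\ell E)^C)$. H\"older's inequality gives $\|\psi\|_{\eta\theta}\le\|\psi\|_\theta^\eta$ for unit vectors and $0<\eta\le1$. Taking $\eta=(\ell E)^{-C}$ with $C$ large completes the proof.
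\end{proof}

\section{Low regularity quantum scheme}\label{sec:scheme}

The scheme consists of a change of variables, an evolution with a bounded interaction, and the inverse change of variables. Its global error follows from the two preceding sections.

\begin{definition}[The quantum scheme]\label{def:scheme}
Given $J$ and $n$, let $U$ and $W$ be as in Definition~\ref{def:UW}. The scheme is the unitary map
\[
\mathcal S_t=U^*e^{-it(H_0+W)}U
\]
on the range of $\Pi_n$, stored as in Section~\ref{sec:vert}.
\end{definition}

In the statements below, auxiliary qubits are zero in both the input and the target vector.

\begin{theorem}[Cost and global error]\label{thm:cutoff}
Under Assumption~\ref{ass:par}, let $E\ge1$, $t\ge0$, $\eps\in(0,1)$ and $\mathfrak p=\ell+E+\log((1+t)/\eps)$. There are $n\le\mathfrak p^C$, a phase $\vartheta$, and a circuit with at most $\mathfrak p^C$ qubits and $(1+t)\mathfrak p^C$ gates, such that the following holds for every unit vector $\psi\in\F_J$ of energy at most $E$. One has $\|\psi-\Pi_n\psi\|\le\eps$, and the circuit maps $\Pi_n\psi$ to within $\eps$ of $e^{i\vartheta}\Pi_ne^{-it\hat H}\psi$.
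\end{theorem}

\begin{proof}
The vector $\psi(s)=e^{-isH}\psi$ has energy at most $E$ for every $s$. So $\|\psi(s)\|_\theta\le2$ for $\theta=\theta_E$, by Theorem~\ref{thm:number}. In particular $\|\psi-\Pi_n\psi\|\le2e^{-\theta\sqrt n}$. By \eqref{local}, the vector $\chi(s)=U\Pi_n\psi(s)$ satisfies
\[
\|i\partial_s\chi-(H_0+c+W)\chi\|\lesssim\Lambda n^4e^{-\theta\sqrt n}.
\]
Since $H_0+c+W$ is Hermitian, Duhamel's formula gives \eqref{strategy}, that is,
\[
\|e^{-ict}\mathcal S_t\Pi_n\psi-\Pi_n\psi(t)\|\lesssim t\Lambda n^4e^{-\theta\sqrt n}.
\]
Take $n=\lceil\mathfrak p^{C}\rceil$ with $C$ large. Both errors are then at most $\eps/2$.

It remains to apply $\mathcal S_t$ with error $\eps/2$. By Proposition~\ref{prop:local}, the unitaries $U$ and $U^*$ take $\mathfrak p^C$ gates and $\cost(W)\le\mathfrak p^C$. On the register, $H_0$ is the diagonal matrix with entries $\omega_1+\dots+\omega_m\le n\Lambda$, and it preserves the code space. So (Q2) applies $e^{-it(H_0+W)}$ with $\mathfrak p^C$ qubits and $(1+t)\mathfrak p^C$ gates.
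\end{proof}

\section{Application to the continuum theory}\label{sec:cont}

We finally bound the error due to the cutoff. Consecutive cutoffs are compared by integrating the dominant oscillations of the top shell. The commutator that remains cancels the increment of the counterterm, and this is where the value of $\mu_J$ is used.

\subsection{Error analysis for the cutoff}

View $\F_{J-1}$ as the subspace of $\F_J$ with no particle of frequency above $\Lambda/2$. In this subsection the truncation level is $n=\lceil\Lambda^{1/100}\rceil$. It serves only the analysis and is unrelated to the $n$ of Theorem~\ref{thm:cutoff}. Let $\iota_J:\F_{J-1}\to\F_J$ be the restriction of the unitary $e^{-\ul S_J}$.

\begin{proposition}\label{prop:rate}
There is an absolute constant $\kappa>0$ such that, for $J\ge2$,
\[
\big\|\iota_J(\hat H_{J-1}+1)^{-1}\iota_J^*-(\hat H_J+1)^{-1}\big\|\lesssim\Lambda^{-\kappa}.
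\]
\end{proposition}

\begin{proof}
We may assume $\Lambda\ge\ell^C$ for any fixed $C$, since otherwise the bound is trivial. Put $E=\Lambda^{1/(800C_1)}$ and $\theta=\theta_E$, so that $\theta\ge n^{-1/4}$ and $E\le n$.

Call a vector \emph{tame} if $\|\chi\|_\theta\le C$. The dressing maps preserve tameness by Lemma~\ref{lem:weight}. On a tame vector, a monomial $\Op(z)$ with at most $8$ legs has norm at most $C\theta^{-8}\|z\|\le Cn^2\|z\|$. Adding or removing truncations in a bounded product of our monomials changes its value on a tame vector by at most $\Lambda^Ce^{-\theta\sqrt n/2}$. This is smaller than any power of $\Lambda$, and we omit such errors.

Let $\nu=\Lambda^{1/2}$. A mode is \emph{soft} if $\omega_k\le\nu$, and $\phi_\nu$ denotes the soft part of the field. A \emph{hard polynomial} is a Hermitian sum of monomials with at most $6$ legs, none of them soft, whose kernels have total $\ell^2$ norm $O(1)$. A constant term $O(1)$ is allowed.

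\emph{Step 1: the counterterm.} Write $S=S_J$ and $Q_\nu=(\mu_J-\mu_{J-1})\int\wick{\phi_\nu^2}$. We claim that
\begin{equation}\label{commJ}
[S,V_J-(1-s)X_J]=c(s)+\mathcal O(s)-2sQ_\nu+\mathcal E(s),
\end{equation}
where $c(s)\in\R$, $\mathcal O(s)$ is a hard polynomial, and $\mathcal E(s)$ has at most $6$ legs and kernels of $\ell^2$ norm $O(\Lambda^{-1/4})$. By Corollary~\ref{cor:comm}, we can put into $\mathcal E(s)$ the commutator with the mass term, and all terms with $4$ or $6$ legs of which one is soft. The remaining nonconstant terms without a soft leg form $\mathcal O(s)$.

This leaves the triple contractions whose two free legs, which have equal frequency, are soft. The contracted legs then include one of frequency above $\Lambda/2$, so the second vertex belongs to $X_J$. These terms are thus the triple contractions in $-s(A_J^*\Gamma_J+\Gamma_J^*A_J)$. Each vertex contributes the factor $g$, counting the four choices of the free leg when $p=4$, and there are $3!$ pairings. Hence $A_J^*\Gamma_J$ contributes
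\[
6g^2\sum_{\omega_k\le\nu}\frac1{\omega_k}\wick{(a_k+a_{-k}^*)(\Sigma_k^+a_k^*+\Sigma_k^-a_{-k})},\qquad
\Sigma_k^\pm=\sum_{k_1+k_2+k_3=k}\frac{\one(\Lambda/2<\max_i\omega_i\le\Lambda)}{\omega_1\omega_2\omega_3(\omega_1+\omega_2+\omega_3\pm\omega_k)} .
\]
If $\Sigma_k^\pm$ is replaced by $\Sigma=\sigma_J-\sigma_{J-1}$, this equals $12g^2\Sigma\int\wick{\phi_\nu^2}=Q_\nu$. So \eqref{commJ} follows once $|\Sigma_k^\pm-\Sigma|\lesssim\Lambda^{-1/4}$.

To see this, parametrise both sums by $(k_1,k_2)$. The two values of $k_3$ differ by at most $\nu$, and the last factor in each denominator is at least $\Lambda/4$. By \eqref{sums}, the pairs for which some frequency is at most $\Lambda^{3/4}$ contribute $O(\Lambda^{-1/4})$. If the two indicators differ, then $\omega_3$ is within $\nu$ of $\Lambda/2$ or $\Lambda$. There are at most $C\nu\Lambda$ such $k_3$, each contributing $O(\Lambda^{-2})$. For all other pairs the summands agree up to a factor $1+O(\Lambda^{-1/4})$.

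\emph{Step 2: the difference of the Hamiltonians.} Let $H'=H_0+V_{J-1}$, acting on $\F_J$. Then $H_J-X_J-H'=B_J+Q_\nu+\mathcal O_*$ with a hard polynomial $\mathcal O_*$. Apply \eqref{step} with $X=X_J$ and $Y=V_J-X_J$, and insert \eqref{commJ}. By Corollary~\ref{cor:comm}(ii), $e^{s\ul S}Q_\nu e^{-s\ul S}=Q_\nu+O(n^2\Lambda^{-1/2})$ on tame vectors. The terms containing $Q_\nu$ therefore cancel. With $D=e^{\ul S}H_Je^{-\ul S}-H'-\int_0^1c(s)\,ds$, we obtain for tame $\chi$
\begin{equation}\label{Dform}
D\chi=\Big(B_J+\mathcal O_*+\int_0^1e^{s\ul S}\mathcal O(s)e^{-s\ul S}ds\Big)\chi+O(n^2\Lambda^{-1/4}).
\end{equation}
By \eqref{Nest} and Lemmas~\ref{lem:low} and~\ref{lem:weight}, it follows that
\begin{equation}\label{Dbound}
\|D\chi\|\lesssim(\theta')^{-6}\qquad\text{if }\|\chi\|_{\theta'}\le C\text{ and }\theta\le\theta'\le\theta_0 .
\end{equation}

\emph{Step 3: $D$ is almost a number at low energy.} Put $\mathsf H=e^{\ul S}\hat H_Je^{-\ul S}$ and $\mathsf H'=H'-\inf\operatorname{spec}H'$. Let $\mathsf P_E$ and $\mathsf P'_E$ be their spectral projections for $[0,E]$. The range of $\mathsf P'_E$ lies in $\F_{J-1}$, since $E<\Lambda/2$. Call a unit vector \emph{admissible} if it lies in one of the two ranges. Admissible vectors are tame by Theorem~\ref{thm:number}. We claim that there is a real number $c'=O(1)$ such that
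\begin{equation}\label{scalar}
|\langle\chi,(D-c')\chi'\rangle|\lesssim\Lambda^{-1/5}\qquad\text{for all admissible }\chi,\chi' .
\end{equation}

Consider Proposition~\ref{prop:local} at level $J$ or $J-1$. Using the image of the Fock vacuum under $U^*$ as a trial state gives $E_0\le c+\|W\|+1$. For a unit vector $\psi$ of energy at most $E$, pairing the vector in \eqref{local} with $U\Pi_n\psi$ then gives
\[
\langle U\psi,H_0U\psi\rangle\le E+2\|W\|+2\lesssim n^5 .
\]
Let $U'=U_{J,0}$. It acts on $\F_{J-1}$ as the dressing map of level $J-1$, while $U'e^{\ul S}$ is that of level $J$. So $\langle U'\chi,H_0U'\chi\rangle\lesssim n^5$ for every admissible $\chi$. Let $\eta$ be the component of $U'\chi$ in which all particles are soft. It is tame, and $\|\chi-U'^*\eta\|^2\lesssim n^5/\nu$. By \eqref{Dbound}, replacing $\chi,\chi'$ by $U'^*\eta,U'^*\eta'$ in \eqref{scalar} costs $O(n^4\Lambda^{-1/4})$.

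The latter vectors lie in $\F_{J-1}$, and every term of $B_J$ has a leg above $\Lambda/2$. So $B_J$ does not contribute. By \eqref{Dform}, it remains to compute $\langle\eta,U_{J,s}\mathcal OU_{J,s}^*\eta'\rangle$ for a hard polynomial $\mathcal O$.

If $2^j\le\nu$, then $[S_j,\mathcal O]=0$. Otherwise, by Corollary~\ref{cor:comm}(ii), $[S_j,\mathcal O]=\mathcal L_j\mathcal O+O(n^2\nu^{-1/2})$ on tame vectors, where $\mathcal L_j\mathcal O$ collects the terms in which all four legs of $S_j$ are contracted. This is a hard polynomial with at most two legs, so $\mathcal L_i\mathcal L_j\mathcal O=0$ for all $i$. Differentiating $e^{-s\ul S_j}(\mathcal O+s\mathcal L_j\mathcal O)e^{s\ul S_j}$ in $s$, and treating the factors of $U_{J,s}$ in turn, we get on tame vectors
\[
U_{J,s}\mathcal OU_{J,s}^*=\mathcal O+s\mathcal L_J\mathcal O+\sum_{j_0\le j<J}\mathcal L_j\mathcal O+O(n^2\Lambda^{-1/4}).
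\]
Between vectors with only soft particles, a hard polynomial acts as its constant term. Since $n^4\Lambda^{-1/4}\lesssim\Lambda^{-1/5}$, this proves \eqref{scalar}.

\emph{Step 4: resolvents.} We have $\mathsf H-\mathsf H'=D-c'+c''$ for some $c''\in\R$. The expectation of the left hand side is nonnegative in the ground state of $\mathsf H'$ and nonpositive in that of $\mathsf H$. So \eqref{scalar} gives $|c''|\lesssim\Lambda^{-1/5}$. Let $1\le E_1\le E$. By \eqref{scalar}, and by \eqref{Dbound} with $\theta'=\theta_{E_1}$,
\[
\|\mathsf P_E(\mathsf H-\mathsf H')\mathsf P'_E\|\lesssim\Lambda^{-1/5},\qquad
\|(\mathsf H-\mathsf H')\mathsf P_{E_1}\|+\|(\mathsf H-\mathsf H')\mathsf P'_{E_1}\|\lesssim E_1^{6C_1}.
\]
Let $\mathsf R=(\mathsf H+1)^{-1}$ and $\mathsf R'=(\mathsf H'+1)^{-1}$. In $\mathsf R'-\mathsf R=\mathsf R(\mathsf H-\mathsf H')\mathsf R'$, split the first factor with $\mathsf P_E$. This gives
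\[
\|(\mathsf R'-\mathsf R)\mathsf P'_{E_1}\|\lesssim\delta:=\Lambda^{-1/5}+E_1^{6C_1}/E .
\]
The compression of $\mathsf R'-\mathsf R$ to the kernel of $\mathsf P'_{E_1}$ is at most $1/E_1$, because $\mathsf R\ge0$. Hence $\mathsf R'-\mathsf R\le1/E_1+\ell^C\delta$. The same holds with the roles exchanged. With $E_1=E^{1/(6C_1+1)}$ we get $\|\mathsf R-\mathsf R'\|\lesssim\Lambda^{-\kappa}$. Finally, $\mathsf R'$ equals $(\hat H_{J-1}+1)^{-1}$ on $\F_{J-1}$ and has norm at most $2/\Lambda$ on its orthogonal complement.
\end{proof}

\subsection{Simulation of the continuum dynamics}

From now on we identify $\F_{J-1}$ with its image under $\iota_J$. Let $\F_\infty$ be the completion of the union of these spaces, and let $\pi_J$ be the orthogonal projection onto $\F_J$. By Proposition~\ref{prop:rate}, the operators $\mathsf R_J=(\hat H_J+1)^{-1}\pi_J$ converge in norm to an operator $\mathsf R_\infty\ge0$ of norm one, and
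\begin{equation}\label{Rrate}
\|\mathsf R_J-\mathsf R_\infty\|\lesssim2^{-\kappa J}.
\end{equation}

\begin{definition}
The continuum $\Phi^4_3$ Hamiltonian is the self-adjoint operator $H_\infty=\mathsf R_\infty^{-1}-1\ge0$ on the closure of the range of $\mathsf R_\infty$.
\end{definition}

\begin{remark}
By \eqref{Rrate}, the eigenvalues of $H_\infty$ are the limits of the excitation energies of the cutoff models. The identifications also respect the field. Let $f$ be a fixed trigonometric polynomial. By Corollary~\ref{cor:comm}(ii), the commutator of $\int f\phi$ with $e^{-\ul S_J}$ is $O(\|f\|_{L^2}2^{-J/4})$ on tame vectors, which is summable in $J$.
\end{remark}

\begin{theorem}[Continuum dynamics]\label{thm:cont}
Let $g>0$, $\mu_*\in\R$, $E\ge1$, $t\ge0$ and $\eps\in(0,1)$, and let $\mathfrak q$ be as in \eqref{claim}. There are $J,n\le\mathfrak q^C$, a phase $\vartheta$, and a circuit with at most $\mathfrak q^C$ qubits and $(1+t)\mathfrak q^C$ gates, such that the following holds for every unit vector $\psi$ in the range of $\one(H_\infty\le E)$. One has $\|\psi-\Pi_n\pi_J\psi\|\le\eps$, and the circuit maps $\Pi_n\pi_J\psi$ to within $\eps$ of
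\[
e^{i\vartheta}\,\Pi_n\pi_J\,e^{-itH_\infty}\psi .
\]
Here $\Pi_n$ is the truncation of the particle number in $\F_J$.
\end{theorem}

\begin{proof}
Let $\varphi:\R\to[0,1]$ be smooth, equal to one on $[0,1]$ and supported in $[-\frac12,2]$. For $x>0$ put
\[
F_t(x)=e^{-it(1/x-1)}\,\varphi\Big(\frac{1/x-1}E\Big)\varphi(x),
\]
and put $F_t(x)=0$ for $x\le0$. This function is smooth and supported in $[1/(2E+1),2]$, and $\|F_t\|_{H^2}\le(2(1+t)E)^C$. For bounded self-adjoint $M$ and $M'$, Fourier inversion and the bound $\|e^{isM}-e^{isM'}\|\le|s|\,\|M-M'\|$ give $\|F_t(M)-F_t(M')\|\le C\|F_t\|_{H^2}\|M-M'\|$. By \eqref{Rrate}, we can therefore choose $J\le C\mathfrak q$ such that
\[
\|F_s(\mathsf R_J)-F_s(\mathsf R_\infty)\|\le\eps/4\qquad\text{for }s=0\text{ and }s=t .
\]
The vector $\psi_J=F_0(\mathsf R_J)\psi$ lies in $\F_J$, has norm at most one, and has energy at most $2E$. Moreover $F_s(\mathsf R_J)\psi=e^{-is\hat H_J}\psi_J$ and $F_s(\mathsf R_\infty)\psi=e^{-isH_\infty}\psi$. Hence
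\[
\|\psi_J-\psi\|\le\eps/4,\qquad\|e^{-it\hat H_J}\psi_J-e^{-itH_\infty}\psi\|\le\eps/4 .
\]
Apply Theorem~\ref{thm:cutoff} to $\psi_J$ with energy $2E$ and accuracy $\eps/4$. Here $\mathfrak p\le C\mathfrak q$, and the triangle inequality gives both claims.
\end{proof}

\end{document}
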